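\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tw]{Definition}
\newtheorem{uw}[tw]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title{Strong convolution singularity and simple spectrum\\ for smooth flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a linear independence criterion for the strong convolution singularity property (SCS), that is, for simplicity of the spectrum of the Gaussian system induced by the reduced maximal spectral type of a flow. We deduce that special flows under symmetric logarithms have the SCS property over every irrational rotation. This answers a question of Ku\l{}aga-Przymus, who treated the third chaos for a null set of rotations. We also prove that, in every genus at least $2$, a typical locally Hamiltonian flow with only simple saddles has both the SCS property and simple spectrum.
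\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
A continuous unitary representation $\cU=(U_t)_{t\in\R}$ on a separable Hilbert space is classified by its maximal spectral type and its multiplicity function. We are interested in the Koopman representation of a measure-preserving flow, restricted to functions of zero mean. Let $\sigma$ be its maximal spectral type and let $V_\sigma$ be the representation of type $\sigma$ and multiplicity one. The flow has \emph{simple spectrum} if $\cU$ is isomorphic to $V_\sigma$. It has the \emph{strong convolution singularity property} (SCS) if the sum $\bigoplus_{n\ge1}V_\sigma^{\odot n}$ of the symmetric tensor powers has simple spectrum. The SCS property forces $\sigma$ to be singular and its convolution powers to be mutually singular.

Lema\'nczyk and Parreau~\cite{LP} established the SCS property for two classes of special flows over rotations $x\mapsto x+\alpha$: those under a smooth roof other than a trigonometric polynomial, for generic $\alpha$, and von Neumann flows, for $\alpha$ with unbounded partial quotients. Their method uses weak limits
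\begin{equation}\label{eq:limit}
U_{t_k}\to\int_\R U_t\,dP(t),
\end{equation}
where $P$ is a probability measure. Ku\l{}aga-Przymus~\cite{K} extended it to the roof
\begin{equation}\label{eq:source}
-\log x-\log(1-x)+g(x),\qquad g\text{ absolutely continuous on }\T,
\end{equation}
which comes from smooth flows on surfaces of genus at least $2$. She proved that $V_\sigma^{\odot3}$ has simple spectrum if the denominators $q_n$ of $\alpha$ satisfy $\liminf q_n^3\|q_n\alpha\|=0$, and left the SCS property as an open question.

Other work on such flows concerns singularity and disjointness. Singularity of $\sigma$ was proved for almost every rotation in~\cite{FL03}, and for typical flows with two isomorphic saddles in genus two in~\cite{CFKU}. Fr\k{a}czek, Kanigowski and Ulcigrai~\cite{FKU} proved it for typical flows with simple saddles in every genus, and they list the multiplicity problem as open, also over rotations. Disjointness of rescalings is studied in~\cite{BK,BU}. We prove the following.
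\begin{itemize}
\item[(A)] The SCS property holds over \emph{every} irrational rotation. The roof may have any finite number of symmetric logarithmic singularities, placed arbitrarily, and $g$ need only have bounded variation (Theorem~\ref{tw:rot}).
\item[(B)] Over almost every interval exchange transformation, every roof with symmetric logarithmic singularities gives a flow with the SCS property \emph{and simple spectrum}. The same holds for the roof~\eqref{eq:source} whenever $\alpha$ has unbounded partial quotients, in particular for all flows in~\cite{K} (Theorem~\ref{tw:iet}).
\end{itemize}
By (B), for a typical locally Hamiltonian flow with simple saddles in any genus, the whole representation $\bigoplus_{n\ge1}\cU^{\odot n}$ has simple spectrum (Corollary~\ref{wn:surf}).

In contrast with~\cite{K}, we never compute the measures $P$ in~\eqref{eq:limit}. We show that the SCS property follows once one of them is non-lattice and the functions $\log\widehat P$ span a space of infinite dimension. The proof uses an analytic version of the trisecant lemma of algebraic geometry. Infinite dimension comes from the rescalings of a single $P$ or, when $\alpha$ has bounded partial quotients, from the fact that exponential tails are not preserved by convolution. Simple spectrum has a different source. On a rigid tower the return time is a convex function of the horizontal coordinate, and its critical point lets a function of $U_{t_k}$ single out a thin subtower on which there is almost no shear.

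\section{Definitions}
The letters $c,C$ denote positive constants which may change from line to line. We write $\mu$ for Lebesgue measure on $\T=[0,1)$ and $\|x\|$ for the distance from $x$ to $\Z$.

\subsection{Spectral theory}
The spectral measure $\sigma_\xi$ of a vector $\xi$ is defined by $\langle U_t\xi,\xi\rangle=\int e^{ist}\,d\sigma_\xi(s)$. The \emph{cyclic space} of $\xi$ is the closed span of its orbit. The representation $V_\sigma$ acts on $L^2(\sigma)$ by multiplication by $e^{ist}$, and $V_\sigma^{\odot n}$ acts on the symmetric functions in $L^2(\sigma^{\otimes n})$ by multiplication by $e^{i(s_1+\dots+s_n)t}$.

For a probability measure $P$ on $\R$ put $\widehat P(s)=\int e^{ist}\,dP(t)$, and let $P_m$ be the image of $P$ under $t\mapsto mt$. We call $P$ \emph{non-lattice} if $|\widehat P(s)|<1$ for all real $s\ne0$. If $P$ has an \emph{exponential moment}, i.e.\ $\int e^{\vep|t|}\,dP(t)<\infty$ for some $\vep>0$, then $\widehat P$ is holomorphic in a strip around $\R$, and
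\[
K_P(z)=\log\int e^{zt}\,dP(t)
\]
is analytic near $0$ with real Taylor coefficients.

\begin{df}
$\cL(\sigma)$ is the set of probability measures $P$ with an exponential moment such that $e^{it_ks}\to\widehat P(s)$ weakly-$*$ in $L^\infty(\sigma)$ for some real sequence $(t_k)$.
\end{df}
An atom $s$ of $\sigma$ satisfies $|\widehat P(s)|=1$ for all $P\in\cL(\sigma)$. Hence, for an ergodic flow, $\sigma$ is continuous as soon as $\cL(\sigma)$ contains a non-lattice measure.

\subsection{Special flows}
Let $T$ be an ergodic automorphism of $([0,1),\mu)$ and let $f$ be integrable with $\inf f>0$. Put $f_0=f-\int f\,d\mu$. The sums $f^{(j)}$, $j\in\Z$, are defined by $f^{(1)}=f$ and $f^{(j+k)}=f^{(j)}+f^{(k)}\circ T^j$. The special flow $T^f$ acts on $X^f=\{(x,r):0\le r<f(x)\}$ by $T^f_t(x,r)=(x,r+t)$, where $(x,r+f(x))$ is identified with $(Tx,r)$. It preserves the normalized area. We put $U_t\xi=\xi\circ T^f_t$, and we regard functions of $x$ also as functions on $X^f$. A sequence of integers $(N_n)$ is a \emph{rigidity sequence} if $\|T^{N_n}x-x\|\to0$ in measure.

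\subsection{Continued fractions}
For irrational $\alpha$, let $a_n$ be its partial quotients and $p_n/q_n$ its convergents, with $q_0=1$. We have $q_{n+2}\ge2q_n$ and
\[
\frac1{2q_{n+1}}<\|q_n\alpha\|<\frac1{q_{n+1}}\le\frac1{a_{n+1}q_n}\qquad(n\ge1).
\]
For $0\le j<q_n$, the points $j\alpha$ are $1/(2q_n)$-separated and lie within $1/q_n$ of $jp_n/q_n$. The Denjoy--Koksma inequality states that $|u^{(q_n)}-q_n\int u\,d\mu|\le\Var u$ for the rotation by $\alpha$.

\subsection{Interval exchange transformations}\label{se:rv}
An interval exchange transformation (IET) is given by a permutation $\pi$, assumed irreducible, and a vector $\lambda$ of $d\ge2$ lengths. We denote the endpoints of the exchanged intervals by $0=\beta_0<\dots<\beta_d=1$. Almost every IET is ergodic~\cite{Ma,Ve}. For vectors and matrices, $|\cdot|$ is the sum of the entries.

We need the following standard facts on Rauzy--Veech induction; see~\cite{Ve} and~\cite[Sections 3 and 4]{AGY}. There is a closed path at $\pi$ in the Rauzy diagram, whose matrix $B_*$ has positive entries, with the properties below. Here $\Delta$ is the set of normalized length vectors whose induction starts with this path, and $\cR$ is the first return map to $\Delta$.
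\begin{itemize}
\item Almost every IET with permutation $\pi$ enters $\Delta$.
\item $\Delta$ splits mod $0$ into countably many pieces, each mapped onto $\Delta$ by $\cR\lambda=B^{-1}\lambda/|B^{-1}\lambda|$. Here $B=B_*B'$, and $B'$ is an invertible non-negative integer matrix depending on the piece.
\item $\cR$ preserves an ergodic probability $\nu$ equivalent to Lebesgue measure, and $\log|B|\in L^1(\nu)$. Moreover $\nu(E\cap\cR^{-n}E')\ge c\,\nu(E)\nu(E')$ whenever $E$ depends only on the first $n$ matrices.
\end{itemize}

\section{Tools}
The lemmas in this section are essentially known, and we include their short proofs. We say that $\sigma$ satisfies $(S_n)$ if, on some Borel set of full measure $\sigma^{\otimes n}$, the sum $s_1+\dots+s_n$ determines $(s_1,\dots,s_n)$ up to a permutation.

\begin{lm}[\cite{LP,KP}]\label{lm:sum}
Let $\sigma$ be a continuous probability measure.
\begin{itemize}
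\item[(a)] If $P\in\cL(\sigma)$, then $\widehat P(s_1)\cdots\widehat P(s_n)$ is $\sigma^{\otimes n}$-almost everywhere a function of $s_1+\dots+s_n$.
\item[(b)] $(S_n)$ implies that $V_\sigma^{\odot n}$ has simple spectrum. If $(S_n)$ holds for all $n$, then $\sigma$ has the SCS property.
\end{itemize}
\end{lm}
\begin{proof}
(a) The product is the weak limit of $e^{it_k(s_1+\dots+s_n)}$, and the functions of the sum form a closed subspace of $L^2(\sigma^{\otimes n})$.

(b) Under $(S_n)$ every symmetric function is almost everywhere a function of the sum, so $V_\sigma^{\odot n}\cong V_{\sigma^{*n}}$. If $\sigma^{*m}\not\perp\sigma^{*n}$, there are random vectors $s\in\R^m$ and $t\in\R^n$ with equal sums and with laws absolutely continuous with respect to $\sigma^{\otimes m}$ and $\sigma^{\otimes n}$. Take an independent copy $(s',t')$. By $(S_{m+n})$, the vector $(s,t')$ is almost surely a permutation of $(t,s')$. By continuity, $(s,t)$ and $(s',t')$ share no coordinate. So $s$ is a permutation of $t$, and $m=n$.
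\end{proof}

The next lemma is a weighted form of a result of Fr\k{a}czek and Lema\'nczyk~\cite{FL05}.

\begin{lm}\label{lm:weak}
Let $(N_n)$ be a rigidity sequence and suppose that $F_n=f^{(N_n)}-c_n$ converges in law to $P$, where $c_n\in\R$. Then, for every bounded continuous $\psi$,
\[
\psi(F_n)\to\int\psi\,dP,\qquad \psi(F_n)U_{c_n}\to\int\psi(t)U_{-t}\,dP(t)
\]
in the weak operator topology. In particular $P\in\cL(\sigma)$ if $P$ has an exponential moment.
\end{lm}
\begin{proof}
By Lusin's theorem, $u\circ T^{N_n}\to u$ in measure for each measurable map $u$ into a separable metric space. Thus $F_n\circ T-F_n=f\circ T^{N_n}-f\to0$ in measure. Every weak-$*$ limit of $\psi(F_n)$ is therefore $T$-invariant, hence constant. This gives the first claim.

It suffices to test the second claim on bounded $\xi$ which are uniformly Lipschitz along orbits. Put $\tilde\xi(x,t)=\xi(T^f_t(x,0))$. Then $U_{c_n}\xi(x,r)=\tilde\xi(T^{N_n}x,r-F_n(x))$. Apply the opening remark to the map $x\mapsto\tilde\xi(x,\cdot)\in C(\R)$. Since $(F_n)$ is tight, $U_{c_n}\xi(x,r)-\tilde\xi(x,r-F_n(x))\to0$ in measure. If $(\chi_k)$ is a fine continuous partition of unity on $\R$ and $t_k\in\operatorname{supp}\chi_k$, then $\tilde\xi(x,r-F_n(x))$ is uniformly close to $\sum_k\chi_k(F_n)U_{-t_k}\xi$. Now apply the first claim to the functions $\psi\chi_k$. Finally, $\psi=1$ gives $e^{-ic_ns}\to\widehat P(s)$.
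\end{proof}

\begin{lm}[cf.~\cite{Ch}]\label{lm:chacon}
Suppose that $\eta_1,\eta_2$ have the same spectral measure and orthogonal cyclic spaces. Then $\dist(\eta_1,Z)^2+\dist(\eta_2,Z)^2\ge\|\eta_1\|^2$ for every cyclic space $Z$.
\end{lm}
\begin{proof}
Identify the sum of the two cyclic spaces with $L^2(\sigma_{\eta_1};\C^2)$, so that $\eta_1,\eta_2$ become the standard basis vectors. The projection of $Z$ to this space consists of functions whose value at $s$ lies in a line depending only on $s$. The squared distances from the two basis vectors to any line add up to $1$.
\end{proof}

\begin{lm}[Boole's identity]\label{lm:boole}
If $w_j>0$ and $\sum w_j=1$, then for any points $x_1,\dots,x_k$ the function $\sum_j w_j\cot\pi(x-x_j)$ on $(\T,\mu)$ has the standard Cauchy law.
\end{lm}
\begin{proof}
Put $\zeta_j=e^{2\pi ix_j}$ and $H(z)=\sum w_j(\zeta_j+z)/(\zeta_j-z)$. Then $H(0)=1$, $\operatorname{Re}H>0$ in the unit disc, and $H(e^{2\pi ix})=i\sum w_j\cot\pi(x-x_j)$. The mean value property of $e^{-tH}$, $t\ge0$, shows that the characteristic function is $e^{-|t|}$.
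\end{proof}

\section{Smooth flows on surfaces}\label{se:surf}
We consider two classes of roofs, always with $\inf f>0$. Over a rotation we take
\begin{equation}\label{eq:rotroof}
f(x)=g(x)-\sum_{i=1}^rC_i\log\|x-\beta_i\|,\qquad r\ge1,\ C_i>0,\ \beta_i\in\T,\ \Var g<\infty .
\end{equation}
This class contains~\eqref{eq:source}. It therefore covers Blokhin's flows~\cite{Bl} studied in~\cite{K}, which exist on every closed orientable surface of genus at least $2$.

Over an IET we take $f=f_*+g$, where
\begin{equation}\label{eq:ietroof}
f_*(x)=-\sum_{\beta_i<x}C_i^+\log(x-\beta_i)-\sum_{\beta_i>x}C_i^-\log(\beta_i-x),\qquad
\sum_{i<d}C_i^+=\sum_{i>0}C_i^->0 .
\end{equation}
Here $C_i^\pm\ge0$, and $g$ is absolutely continuous on each exchanged interval, with $g'\in L^1(\mu)$.

A smooth area-preserving flow on a closed orientable surface is called \emph{locally Hamiltonian}; it is given by a closed $1$-form. Suppose that all its fixed points are simple saddles. A property of such flows is \emph{typical} if it holds for Lebesgue almost every vector of periods of the form relative to the saddles. A typical flow is measurably isomorphic to a special flow over an IET under a roof of class~\eqref{eq:ietroof}. Moreover, a property which holds for almost every IET and all such roofs is typical. For this standard reduction see~\cite{Ul,FKU} and~\cite[Lemma 2.4]{BU}.\footnote{The regularity of $g$ can be seen directly. In Morse coordinates the passage time near a saddle is $\int_x^1V(u,x/u)\,du/u$ with $V$ smooth. This is $-V(0,0)\log x$ plus a function whose derivative is $O(|\log x|)$.}

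\section{Results}

\subsection{New tools -- the main propositions}

\begin{pr}\label{pr:main}
Let $\sigma$ be a continuous probability measure such that $\cL(\sigma)$ contains a non-lattice measure. If the germs at $0$ of the function $z$ and of the functions $K_P(z)$, $P\in\cL(\sigma)$, span a space of dimension at least $n+2$, then $(S_n)$ holds. If the dimension is infinite, then $\sigma$ has the SCS property.
\end{pr}

\begin{wn}\label{wn:resc}
Let $\sigma$ be continuous and let $P$ be non-lattice and not Gaussian. If $P_m\in\cL(\sigma)$ for all $m\ge1$, then $\sigma$ has the SCS property.
\end{wn}
\begin{proof}
By Marcinkiewicz's theorem~\cite{Lu}, $K_P$ is a polynomial only for Gaussian and Dirac measures. So our $K_P$ has infinitely many non-zero Taylor coefficients. A finite relation $\sum_mb_mK_P(mz)=0$ gives $\sum_mb_mm^k=0$ for infinitely many $k$, whence all $b_m=0$. Thus the functions $K_{P_m}$ are linearly independent.
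\end{proof}

The second criterion concerns an ergodic IET $T$ and a roof of class~\eqref{eq:ietroof}.

\begin{df}
Intervals $J_n=(b_n,b_n+w_n)$ and heights $h_n\to\infty$ form a sequence of \emph{regular towers} if the following hold.
\begin{itemize}
\item[(T1)] The floors $T^jJ_n$, $0\le j<h_n$, are disjoint intervals containing no $\beta_i$. Moreover $h_nw_n\to1$, and $T^{h_n}$ translates $J_n$ by $\delta_n=o(w_n)$.
\item[(T2)] Some $\beta_i$ with $C_i^+>0$ has a floor on its right at distance $o(w_n)$, and some $\beta_i$ with $C_i^->0$ has a floor on its left at distance $o(w_n)$.
\item[(T3)] For some $x_n$ in the middle third of $J_n$, the numbers $\kappa_{n,j}=w_n|(f_*')^{(j)}(x_n)|$ satisfy
\[
\sup_n\Big(\kappa_{n,h_n}+\frac1{h_n}\sum_{j<h_n}\kappa_{n,j}^{1/2}\Big)<\infty .
\]
\end{itemize}
\end{df}

\begin{pr}\label{pr:towers}
If regular towers exist, then $T^f$ has the SCS property and simple spectrum.
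\end{pr}

\begin{proof}[Outline of the proofs]
By Lemma~\ref{lm:sum}, two typical points with the same sum solve a system of analytic equations. Since $\sigma$ is continuous, only $n$-dimensional families of solutions matter. Such a family gives a curve all of whose $n$-secant planes meet it again, which is impossible in a space of large dimension. This proves Proposition~\ref{pr:main}.

On regular towers, $f^{(h_n)}$ has a convex limit profile $F$, and Corollary~\ref{wn:resc} applies to the law of $F$. The density of this law is unbounded at $\min F$. We use this to construct a function of the Koopman operator which acts almost as a cut-off to a thin subtower. If the spectrum were not simple, this would contradict Lemma~\ref{lm:chacon}.
\end{proof}

\subsection{New tools -- technical details}

\subsubsection{Secants of analytic curves}
The following lemma adapts the classical proof of the trisecant lemma; compare the general position theorem in~\cite[Chapter III]{ACGH}.

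\begin{lm}\label{lm:secant}
Let $D\subset\C$ be a domain and $\gamma\colon D\to\C^N$ a holomorphic map with first coordinate $1$, whose values span a space $W$ of dimension at least $n+2$. Let $O\subset D^n$ be a polydisc on which $\gamma(s_1),\dots,\gamma(s_n)$ are independent, and let $E(s)$ be their span. If $v\colon O\to D$ is holomorphic and $\gamma(v(s))\in E(s)$ on $O$, then $\gamma(v(s))\equiv\gamma(s_k)$ for some $k$.
\end{lm}
\begin{proof}
Let $E\subset W$ have codimension at least $2$. Then $\gamma$ and $\gamma'$ are independent modulo $E$ at some point, since otherwise $\gamma$ modulo $E$ would stay on one line. Fix $k\ne l$. Choosing first $s_k$, then $s_l$, and then the remaining coordinates, we find a point of $D^n$ at which the $n+2$ vectors
\[
\gamma(s_1),\dots,\gamma(s_n),\ \gamma'(s_k),\ \gamma'(s_l)
\]
are independent. By analyticity they are independent on a dense set.

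Write $\gamma(v(s))=\sum_ie_i(s)\gamma(s_i)$ with $e_i$ holomorphic. Differentiating in $s_k$ and in $s_l$, we see that $e_k\gamma'(s_k)$ and $e_l\gamma'(s_l)$ both lie in $E(s)+\C\gamma'(v(s))$, a space of dimension at most $n+1$. Hence $e_ke_l\equiv0$. So at most one $e_k$ is not identically zero, and the first coordinate shows that it equals $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:main}]
Choose $Q_1,\dots,Q_N\in\cL(\sigma)$ such that $Q_1$ is non-lattice and $z,K_{Q_1},\dots,K_{Q_N}$ span a space of dimension at least $n+2$. Let $D$ be a strip around $\R$ in which all $\widehat Q_j$ are holomorphic, with their zeros removed. Put
\[
\gamma=\Big(1,\frac{\widehat Q_1'}{\widehat Q_1},\dots,\frac{\widehat Q_N'}{\widehat Q_N}\Big),\qquad
\Phi(s)=\Big(\sum_{i=1}^ns_i,\ \prod_{i=1}^n\widehat Q_1(s_i),\dots,\prod_{i=1}^n\widehat Q_N(s_i)\Big).
\]
Since $K_{Q_j}(0)=0$, the values of $\gamma$ span a space of dimension at least $n+2$. On $D^n$, the vector $\partial_i\Phi(s)$ is the image of $\gamma(s_i)$ under an invertible diagonal matrix which depends only on $\Phi(s)$.

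The zero set of a non-zero real-analytic function on a box is $\sigma^{\otimes n}$-null, by Fubini's theorem, induction on $n$ and the continuity of $\sigma$. Hence the set $\Omega$ of $s\in(D\cap\R)^n$ for which $\gamma(s_1),\dots,\gamma(s_n)$ are independent has full measure. Let
\[
Z=\{(s,t)\in\Omega^2:\ \Phi(s)=\Phi(t),\ t\text{ is not a permutation of }s\}.
\]
By Lemma~\ref{lm:sum}(a), $\Phi$ is almost everywhere a function of the sum. So $(S_n)$ follows if the first projection of $Z$ is null. By the Lindel\"of property, it suffices to prove this near each $(s^0,t^0)\in Z$.

The map $\Phi$ is an immersion at $t^0$, so $L\circ\Phi$ is biholomorphic near $t^0$ for some linear map $L$ onto $\C^n$. Consequently there is a holomorphic map $v=(v_1,\dots,v_n)$ on a small polydisc $O$ around $s^0$, with $v(s^0)=t^0$, such that every $(s,t)\in Z$ near $(s^0,t^0)$ has $t=v(s)$. Such $s$ are zeros of $\Phi\circ v-\Phi$. It remains to show that this function does not vanish identically.

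Suppose that it does. Differentiation gives
\begin{equation}\label{eq:tangent}
\gamma(s_i)=\sum_{k=1}^n\partial_iv_k(s)\,\gamma(v_k(s)),\qquad 1\le i\le n .
\end{equation}
Thus the vectors $\gamma(v_k(s))$ form a basis of $E(s)$. By Lemma~\ref{lm:secant}, $\gamma(v_k(s))=\gamma(s_{\tau(k)})$ for a permutation $\tau$. Substituting in~\eqref{eq:tangent}, we get $\partial_iv_k=\delta_{i,\tau(k)}$. So $v_k(s)=s_{\tau(k)}+d_k$, and $d_k$ is real because $v(s^0)=t^0$. Then $\gamma(z+d_k)=\gamma(z)$ identically, and hence $\widehat Q_1(z+d_k)=\widehat Q_1(d_k)\widehat Q_1(z)$. Taking $z=-d_k$ gives $|\widehat Q_1(d_k)|=1$, so $d_k=0$. Thus $t^0$ is a permutation of $s^0$, a contradiction.

The last assertion follows from Lemma~\ref{lm:sum}(b).
\end{proof}

\subsubsection{The limit profile of regular towers}
Given regular towers, put $G_{n,j}(y)=f^{(j)}(b_n+yw_n)$ for $0<y<1$ and $0\le j\le h_n$. Define the horizontal coordinate $y_n$ by $y_n(T^j(b_n+yw_n))=y$ for $0\le j<h_n$, and put $y_n=1/2$ outside the tower.

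\begin{lm}\label{lm:profile}
After passing to a subsequence, the following hold.
\begin{itemize}
\item[(a)] For every $y\in(0,1)$ and $\eta>0$ there is a neighbourhood $Y$ of $y$ such that, for large $n$, we have $\osc_YG_{n,j}\le\eta$ for all but $\eta h_n$ indices $j<h_n$.
\item[(b)] There are constants $c_n$ and a strictly convex $C^1$ function $F$ on $(0,1)$, with $\min F=0$ and $F(y)\asymp-\log(y(1-y))$ near the endpoints, such that for every $m\in\Z$
\[
f^{(mh_n)}-mc_n-mF(y_n)\to0\quad\text{in measure.}
\]
\end{itemize}
\end{lm}
\begin{proof}
Let $G^*_{n,j}$ be the contribution of $f_*$ to $G_{n,j}$. The floors are disjoint and avoid the $\beta_i$. So among the points $T^j(b_n+yw_n)$, the $k$-th one to the right of $\beta_i$ is at distance at least $(k-1+y)w_n$ from it, and similarly on the left. Therefore
\[
0\le(G^*_{n,j})''(y)\le C\big(y^{-2}+(1-y)^{-2}\big).
\]
On a compact subinterval of $(0,1)$ this gives $|(G^*_{n,j})'|\le\kappa_{n,j}+C$.

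The floors are short and nearly fill $[0,1)$, so $\mathbf 1_Y(y_n)\to|Y|$ weakly-$*$ for every interval $Y\subset(0,1)$. Hence the variation of $G_{n,j}-G^*_{n,j}$ on $Y$ is at most $|Y|\,\|g'\|_1+o(1)$, uniformly in $j$. For $j=h_n$, its increment over $Y$ tends to $|Y|\int g'\,d\mu$. Now (a) follows from (T3) and Markov's inequality.

By (T2) we also have $(G^*_{n,h_n})''(y)\ge c((y+o(1))^{-2}+(1-y+o(1))^{-2})$. By (T3) and the Arzel\`a--Ascoli theorem, along a subsequence $G_{n,h_n}-c_n$ converges pointwise to a function $F$, for suitable $c_n$. The derivative $F'$ is locally Lipschitz and $F''\asymp y^{-2}+(1-y)^{-2}$ almost everywhere. Adjust $c_n$ so that $\min F=0$.

If $x=b_n+yw_n$ and $x+\delta_n\in J_n$, the cocycle identity gives
\[
f^{(h_n)}(T^jx)=G_{n,h_n}(y)+G_{n,j}(y+\delta_n/w_n)-G_{n,j}(y).
\]
By (a) and dominated convergence in $y$, this proves (b) for $m=1$. The general case follows because $y_n\circ T^{h_n}-y_n\to0$ in measure.
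\end{proof}

\subsubsection{Proof of the criterion for simple spectrum}
\begin{proof}[Proof of Proposition~\ref{pr:towers}]
Let $P$ be the law of $F$. It is continuous, is carried by $[0,\infty)$, and has an exponential moment. By (T1), $(mh_n)$ is a rigidity sequence for each $m$. Lemmas~\ref{lm:weak} and~\ref{lm:profile} give $P_m\in\cL(\sigma)$ for all $m$. So $\sigma$ is continuous, and Corollary~\ref{wn:resc} gives the SCS property. The same lemmas show that
\begin{equation}\label{eq:joint}
\langle\psi(F(y_n))U_{mc_n}\xi,\xi\rangle\to\iint\psi(t)e^{-imst}\,dP(t)\,d\sigma_\xi(s)
\end{equation}
for all $m\in\Z$, $\xi\in L^2(X^f)$ and bounded continuous $\psi$.

Suppose that the spectrum is not simple. Then there are $s_0\ne0$ and unit vectors $\xi_1,\xi_2$ with orthogonal cyclic spaces and a common spectral measure $\rho$ carried by $\{s:|s/s_0-1|\le1/100\}$. Let $y_0$ be the minimum point of $F$. For small $\vep>0$ put
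\[
\psi(t)=\max(0,1-|t|/\vep),\qquad \chi(e^{i\theta})=\psi(\theta/s_0)\quad(|\theta|\le\pi),
\]
and write $\|\psi\|$ for the norm in $L^2(P)$. Let $\Psi_n$ equal $\psi(F(y_n))$ on the tower and $0$ elsewhere. By~\eqref{eq:joint}, $\|\Psi_n\xi\|\to\|\psi\|\,\|\xi\|$ for every $\xi$.

\medskip\noindent\emph{Step 1. For small $\vep$ and $i=1,2$,}
\begin{equation}\label{eq:cutoff}
\lim_n\|\chi(U_{c_n})\xi_i-\Psi_n\xi_i\|<\|\psi\|/10 .
\end{equation}
Expand the square of the norm, approximate $\chi$ uniformly by trigonometric polynomials, and apply~\eqref{eq:joint}. The square of the limit equals
\begin{equation}\label{eq:error}
\iint|\chi(e^{-ist})-\psi(t)|^2\,dP(t)\,d\rho(s).
\end{equation}
Since $F$ is convex, the function $t\mapsto P([0,t])$ is concave, so $P$ has a non-increasing density on $(0,\infty)$. In particular
\[
\|\psi\|^2\ge\tfrac14P([0,\vep/2])\ge\tfrac1{16}P([0,2\vep]).
\]
Since $F'(y_0)=0$, we have $P([0,2\vep])/\vep\to\infty$ as $\vep\to0$. Thus $\vep=o(\|\psi\|^2)$.

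For $0\le t\le2\vep$, the integrand of~\eqref{eq:error} is $|\psi(st/s_0)-\psi(t)|^2\le1/2500$. For $t>2\vep$, it is at most $1$ and vanishes unless $t$ is within $2\vep$ of $2\pi k/|s|$ for some $k\ge1$. As the density is non-increasing, these $t$ have total $P$-measure $O(\vep)$, uniformly in $s$. So~\eqref{eq:error} is at most $(16/2500+o(1))\|\psi\|^2$, which proves~\eqref{eq:cutoff}.

\medskip\noindent\emph{Step 2. The thin subtower.}
Put $Y=\{F\le\vep\}$ and $L_n=\min_YG_{n,h_n}$. The points $T^f_t(b_n+yw_n,0)$ with $y\in Y$ and $0\le t<L_n$ are distinct, and area is proportional to $dy\,dt$ in these coordinates. Let $H_n$ be the space of functions which vanish outside this set and have the form $\psi(F(y))u(t)$ on it, with $u\in L^2(0,L_n)$. We claim that for every $\xi\in L^2(X^f)$
\begin{equation}\label{eq:thin}
\lim_{\vep\to0}\ \limsup_n\ \frac{\dist(\Psi_n\xi,H_n)}{\|\psi\|}=0 .
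\end{equation}
The upper limit is a $1$-Lipschitz function of $\xi$. We may therefore assume that $\xi$ is continuous, with compact support in the open set $O=\{(x,r):x\notin\{\beta_i\},\ 0<r<f(x)\}$. Extend $\xi$ by zero to the plane, and let $\omega$ be its modulus of continuity. Let $\eta>0$ be less than half the distance from its support to the complement of $O$.

The interval $Y$ shrinks to $y_0$ as $\vep\to0$. By Lemma~\ref{lm:profile}(a), for small $\vep$ and large $n$, the set $\mathcal G$ of $j<h_n$ with $\osc_YG_{n,j}\le\eta$ omits at most $\eta h_n$ indices. Put
\[
u(t)=\sum_{j\in\mathcal G}\xi\big(T^j(b_n+y_0w_n),\,t-G_{n,j}(y_0)\big).
\]
For $y\in Y$, the point $(T^j(b_n+yw_n),t-G_{n,j}(y))$ is within $\eta+w_n\le2\eta$ of the argument of the $j$-th term. If that term is non-zero, this point lies in $O$, that is, $G_{n,j}(y)<t<G_{n,j+1}(y)$. Hence $u$ is supported in $[0,L_n]$. Moreover, the corresponding element of $H_n$ differs from $\Psi_n\xi$ by at most $\omega(2\eta)\Psi_n$ over the floors with $j\in\mathcal G$, and by at most $\|\xi\|_\infty\Psi_n$ over the others. The difference vanishes above a height depending only on $\xi$. The integral of $\Psi_n^2$ over each floor is $w_n\|\psi\|^2$. So the squared norm of the difference is at most $C_\xi(\omega(2\eta)^2+\eta)\|\psi\|^2$. This proves~\eqref{eq:thin}.

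\medskip\noindent\emph{Step 3. Conclusion.}
The cyclic space of $\psi(F(y))\mathbf 1_{[0,\tau)}(t)$ contains $\psi(F(y))\mathbf 1_{[k\tau,(k+1)\tau)}(t)$ whenever $k\ge0$ and $(k+1)\tau\le L_n$. Letting $\tau\to0$, we see that any two elements of $H_n$ are arbitrarily close to a single cyclic space. So Lemma~\ref{lm:chacon} holds with $H_n$ in place of $Z$.

The vectors $\eta_i=\chi(U_{c_n})\xi_i$ have the same spectral measure and orthogonal cyclic spaces. Fix a small $\vep$ and then a large $n$. By~\eqref{eq:cutoff} and~\eqref{eq:thin}, $\dist(\eta_i,H_n)\le\|\psi\|/5$ and $\|\eta_1\|\ge4\|\psi\|/5$. This contradicts Lemma~\ref{lm:chacon}.
\end{proof}

\subsection{Application}

\begin{tw}\label{tw:rot}
Let $T$ be any irrational rotation and let $f$ be any roof of class~\eqref{eq:rotroof}. Then $T^f$ has the SCS property.
\end{tw}

\begin{tw}\label{tw:iet}
The flow $T^f$ has the SCS property and simple spectrum in each of the following cases.
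\begin{itemize}
\item[(a)] $T$ belongs to a certain full measure set of IETs with a given irreducible permutation, and $f$ is any roof of class~\eqref{eq:ietroof}.
\item[(b)] $T$ is a rotation with unbounded partial quotients, and $f(x)=g(x)-C_1\log(x(1-x))$, where $C_1>0$, $g$ is absolutely continuous on $[0,1]$ and $\inf f>0$.
\end{itemize}
\end{tw}

Together with Section~\ref{se:surf}, part (a) gives the following.

\begin{wn}\label{wn:surf}
On any closed orientable surface of genus at least $2$, a typical locally Hamiltonian flow with only simple saddles has the SCS property and simple spectrum. Equivalently, its Koopman representation $\cU$ on functions of zero mean is such that $\bigoplus_{n\ge1}\cU^{\odot n}$ has simple spectrum.
\end{wn}

\begin{uw}
For rotations with bounded partial quotients, Theorem~\ref{tw:rot} gives the SCS property, but we do not determine the multiplicity of the flow itself.
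\end{uw}

\subsubsection{Limit distributions over rotations}
Until the end of Section~\ref{se:bounded}, $Tx=x+\alpha$ and $f$ is of class~\eqref{eq:rotroof}. Put
\[
d_s(N,h)=\int\big|e^{isf^{(N)}(x+h)}-e^{isf^{(N)}(x)}\big|\,dx .
\]

\begin{lm}\label{lm:cauchy}
Fix $s\ne0$. If $N\ge1$ and $h\ne0$ vary so that $Nh\to0$, then $d_s(N,h)\to0$ and $d_s(N,h)/(N|h|)\to\infty$. Consequently, every limit law of a sequence $f_0^{(N_n)}$ with $N_n\ge1$ is non-lattice.
\end{lm}
\begin{proof}
We may take $h>0$. Adding to $f$ a function $u$ of bounded variation changes $d_s$ by at most $|s|Nh\Var u$. So we may assume that $f=-\sum C_i\log|\sin\pi(x-\beta_i)|$. By Lemma~\ref{lm:boole}, $(f^{(N)})'/N$ has the law of a fixed Cauchy variable $X$. For $x$ outside a set of measure $rNh$, the function $f^{(N)}$ is convex on $[x,x+h]$, so its difference quotient lies between its derivatives at the two ends. Hence
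\[
\frac{f^{(N)}(x+h)-f^{(N)}(x)}{Nh}\to X\quad\text{in law.}
\]
This gives the first limit. The second follows from Fatou's lemma, since $X$ is not integrable.

If a limit law $P$ had $|\widehat P(s)|=1$, then $e^{isf_0^{(N_n)}}$ would converge in $L^1$ to a constant. Then $d_s(N_n,\eta/N_n)\to0$ for every $\eta>0$, which contradicts the second limit when $\eta$ is small.
\end{proof}

Put $\varphi_q(x)=\log^+\frac1{2q\|x\|}$ and $A_n=\max(a_1,\dots,a_n)$. The next estimate is close to the bound for trigonometric products in~\cite{AJM}.

\begin{lm}\label{lm:dk}
For $q=q_n$,
\[
\Big|f_0^{(q)}(x)-\sum_{i=1}^rC_i\varphi_q^{(q)}(x-\beta_i)\Big|\le C\Big(1+\frac{A_n}{a_{n+1}}\Big).
\]
\end{lm}
\begin{proof}
The function $v=\varphi_1-\varphi_q$ is Lipschitz and has mean $1-1/q$. By the Denjoy--Koksma inequality for $g$, it suffices to bound the oscillation of $v^{(q)}$.

Write $v'=u_1+\dots+u_n$, where $u_k(x)=-1/x$ for $1/(2q_k)<|x|<1/(2q_{k-1})$ and $u_k=0$ elsewhere on $[-1/2,1/2]$. Then $u_k$ has zero mean, $\Var u_k\le8q_k$, and $\|u_k\|_1=2\log(q_k/q_{k-1})\le2A_n$. The Denjoy--Koksma inequality gives $|(v')^{(q)}|\le8\sum_{k\le n}q_k\le Cq$. So $v^{(q)}$ is $Cq$-Lipschitz.

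An orbit segment of length $j<q$ splits into at most $A_n$ blocks of each of the lengths $q_{n-1},\dots,q_k$ and a remainder shorter than $q_k$. Each block contributes at most $8q_k$ to $|u_k^{(j)}|$. The remainder contributes at most $\sup|u_k|^{(q_k)}\le(2A_n+8)q_k$. Hence
\[
|(v')^{(j)}|\le CA_n\sum_{k\le n}(n-k+1)q_k\le CA_nq .
\]
It follows that
\[
|v^{(q)}(j\alpha)-v^{(q)}(0)|=|v^{(j)}(q\alpha)-v^{(j)}(0)|\le CA_nq\|q\alpha\|\le CA_n/a_{n+1}.
\]
Since the points $j\alpha$, $j<q$, are $2/q$-dense, the lemma follows.
\end{proof}

Let $E_i(N)=\{\beta_i-j\alpha:0\le j<N\}$. The set $E_i(q_n)$ is $1/(2q_n)$-separated, so in each sum $\varphi_q^{(q)}$ the terms other than the largest contribute $O(1)$. Thus, along any sequence on which $A_n/a_{n+1}$ is bounded, we have for $N=q_n$
\begin{equation}\label{eq:shape}
f_0^{(N)}(x)=\sum_{i=1}^rC_i\log^+\frac1{N\dist(x,E_i(N))}+O(1).
\end{equation}
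In particular these functions are uniformly bounded below and have a uniformly bounded exponential moment.

\subsubsection{Bounded partial quotients}\label{se:bounded}
Assume that $(a_n)$ is bounded. Then the points $j\alpha$, $|j|<N$, are $c/N$-separated for every $N$. Fix $k\ge1$ and let $N=q_n+q_{n+k}$. We have
\[
f_0^{(N)}=f_0^{(q_{n+k})}+f_0^{(q_n)}\circ T^{q_{n+k}},
\]
and $q_n\asymp q_{n+k}\asymp N$. So~\eqref{eq:shape} holds for these $N$ as well, with an error depending on $k$ but not on $n$.

\begin{lm}\label{lm:tail}
Let $Q$ be a limit law, as $n\to\infty$, of $f_0^{(q_n)}$ or of $f_0^{(q_n+q_{n+k})}$ with $k$ fixed. Then there is a sum $W$ of a non-empty subfamily of $C_1,\dots,C_r$ such that $K_Q$ is analytic on $(-\infty,1/W)$ and
\[
K_Q(z)=-\log(1/W-z)+O(1)\qquad\text{as }z\uparrow1/W .
\]
\end{lm}
\begin{proof}
Each difference set $E_i(N)-E_{i'}(N)$ is $c/N$-separated. So the distances smaller than $c/(2N)$ between points of $E=\bigcup_iE_i(N)$ take at most $r^2$ values. Passing to a subsequence, we find $\vep>0$ and $\eta_n\to0$ such that any two points of $E$ are at distance either at most $\eta_n/N$ or at least $\vep/N$.

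For large $n$ this splits $E$ into clusters, at least $N$ and at most $rN$ in number, each meeting each $E_i(N)$ at most once. Mark one point in every cluster. Define the weight of a cluster as the sum of the $C_i$ for which it meets $E_i(N)$. Passing to a further subsequence, the number of clusters of weight $W$ is $(p_W+o(1))N$.

By~\eqref{eq:shape}, $f_0^{(N)}=W\log(1/u)+O(1)$ at distance $u/N$ from a marked point of weight $W$, provided $2\eta_n\le u\le\vep/2$. At distance at least $\vep/(2N)$ from all marked points, $f_0^{(N)}=O(1)$. The remaining set has measure tending to $0$. Hence $Q((t,\infty))\asymp e^{-t/W}$ for large $t$, where $W$ is the largest weight with $p_W>0$. Since the support of $Q$ is bounded below, the lemma follows.
\end{proof}

\begin{lm}\label{lm:indep}
For each $s\in\R$, as $k\to\infty$ and uniformly in $n$,
\[
\int e^{isf_0^{(q_n+q_{n+k})}}d\mu-\int e^{isf_0^{(q_n)}}d\mu\int e^{isf_0^{(q_{n+k})}}d\mu\to0 .
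\]
\end{lm}
\begin{proof}
Put $u=e^{isf_0^{(q_{n+k})}}$, $v=e^{isf_0^{(q_n)}}\circ T^{q_{n+k}}$ and $M=q_{n+\lfloor k/2\rfloor}$. Both $M/q_{n+k}$ and $q_n/M$ tend to $0$ uniformly in $n$. For $1\le j<M$, the cocycle identity and Lemma~\ref{lm:cauchy} give
\[
\|u\circ T^j-u\|_1=d_s(j,\|q_{n+k}\alpha\|)\to0 .
\]
The points $-j\alpha$, $j<M$, lie within $1/M$ of distinct multiples of $1/M$. Hence
\[
\Big\|\frac1M\sum_{j<M}v\circ T^{-j}-\int v\,d\mu\Big\|_1\le\sup_{|h|\le2/M}d_s(q_n,h)\to0 .
\]
Therefore $\int uv=\frac1M\sum_{j<M}\int u\cdot v\circ T^{-j}+o(1)=\int u\int v+o(1)$.
\end{proof}

\begin{lm}\label{lm:dim}
The functions $K_Q$, where $Q$ ranges over the limit laws in Lemma~\ref{lm:tail}, span a space of infinite dimension.
\end{lm}
\begin{proof}
The laws of $f_0^{(q_n)}$, $n\ge1$, lie in a compact metrizable set of measures, so they form a point of a compact shift space. By Birkhoff's recurrence theorem, the $\omega$-limit set of this point contains a recurrent point $(R_k)_{k\ge0}$. Thus there are sequences $n_l\to\infty$ and $k_j\to\infty$ such that $f_0^{(q_{n_l+k})}$ converges in law to $R_k$ for every $k$, and $R_{k_j}\to R_0$. By a diagonal argument we may assume that $f_0^{(q_{n_l}+q_{n_l+k})}$ converges in law to some $Q_k$ for every $k\ge1$.

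By Lemma~\ref{lm:indep}, $Q_{k_j}\to R_0*R_0$. The measures $Q_k$ have a uniformly bounded exponential moment, so
\begin{equation}\label{eq:double}
K_{Q_{k_j}}\to2K_{R_0}\quad\text{pointwise on an interval around }0 .
\end{equation}
Passing to a subsequence, Lemma~\ref{lm:tail} gives the same number $W$ for all $Q_{k_j}$. Let $W_0$ be the number it gives for $R_0$.

Suppose that the span $\mathcal V$ of the functions $K_{Q_{k_j}}$ on $(-\infty,1/W)$ has finite dimension. By analyticity, evaluations at finitely many points near $0$ separate the elements of $\mathcal V$. So by~\eqref{eq:double} the sequence converges in $\mathcal V$ to some $K$, and $K=2K_{R_0}$ near $0$. The linear functional
\[
\Lambda(H)=\lim_{z\uparrow1/W}\frac{H(z)}{-\log(1/W-z)}
\]
is well defined on $\mathcal V$ and equals $1$ on every $K_{Q_{k_j}}$. Hence $\Lambda(K)=1$. The functions $K$ and $2K_{R_0}$ are analytic up to $1/W$ and $1/W_0$ respectively, and tend to infinity there. As they agree near $0$, we get $W=W_0$ and $K=2K_{R_0}$. Then $\Lambda(K)=2$, a contradiction.
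\end{proof}

\subsubsection{Existence of regular towers}

\begin{lm}\label{lm:rottowers}
Regular towers exist in case (b) of Theorem~\ref{tw:iet}.
\end{lm}
\begin{proof}
View $T$ as an exchange of two intervals, with $f_*=-C_1\log(x(1-x))$. Let $p/q$ run through convergents such that $\delta=q\alpha-p$ satisfies $q\delta\to0$. Consider any of the $q$ intervals $J=(k/q+|\delta|,(k+1)/q-|\delta|)$. For $0\le j\le q$, the interval $T^jJ$ lies in the arc $((k+jp)/q,(k+jp+1)/q)$. This gives (T1) with height $q$, and (T2) at the points $0$ and $1$.

We have $f_*'(x)=-C_1\pi\cot\pi x+O(1)$. By Lemma~\ref{lm:boole}, $\int|(f_*')^{(j)}/q|^{1/2}\,d\mu\le C$ for all $j\le q$. The middle thirds of the intervals $J$ have total measure close to $1/3$. By Markov's inequality, one of them contains a point satisfying (T3).
\end{proof}

The cancellations behind the next lemma were found by Ulcigrai~\cite{Ul}. The idea of combining them with rigidity, through the product structure of the induction, is from~\cite{FKU}. We give a direct proof of the form we need.

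\begin{lm}\label{lm:iettowers}
Almost every IET has a sequence of towers which is regular for all roofs of class~\eqref{eq:ietroof}.
\end{lm}
\begin{proof}
We use the notation of Section~\ref{se:rv}. Constants may depend on $T$ and $f$. Call the successive visits to $\Delta$ \emph{levels} $0,1,2,\dots$. At level $m$, the induced IET has lengths $\lambda^{(m)}_a$ and return times $h^{(m)}_a$, and $\lambda^{(m-1)}=B_m\lambda^{(m)}$. Put $\ell_m=|\lambda^{(m)}|$. Positivity of $B_*$ gives
\[
c\ell_m\le\lambda_a^{(m)}\le\ell_m,\qquad h_a^{(m)}\le C/\ell_m,\qquad \ell_m\le\ell_{m-1}/2 .
\]
The floors of the $d$ towers of level $m$ partition $[0,1)$, and each $\beta_i$ is an endpoint of floors. A \emph{passage} is an orbit segment running once through a tower. A floor of level $m-1$ consists of at most $|B_m|$ floors of level $m$. A passage of level $m$ consists of at most $|B_m|$ passages of level $m-1$. For an orbit segment $S$ and a set $E$, put
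\[
D(S,E)=\big|\#(S\cap E)-\mu(E)\,\#S\big| .
\]

\emph{Step 1. Passages.}
The matrix $B_*$ maps the non-negative cone to a set of finite diameter in the Hilbert metric, and it contracts this metric by a factor $\theta\in[1/2,1)$. The matrices $B'$ do not expand it. For $k>m$, the vector $\lambda^{(m)}$ and the columns of $M=B_{m+1}\cdots B_k$ are therefore within $C\theta^{k-m}$ of each other. Since $\sum_ah_a^{(m)}\lambda_a^{(m)}=1$ and $\sum_ah_a^{(m)}M_{ab}=h_b^{(k)}$, we obtain
\[
|M_{ab}-h_b^{(k)}\lambda_a^{(m)}|\le C\theta^{k-m}h_b^{(k)}\lambda_a^{(m)}\le C\theta^{k-m}\ell_m/\ell_k .
\]
A passage through tower $b$ of level $k$ visits each floor of tower $a$ of level $m$ exactly $M_{ab}$ times. Also $\ell_n/\ell_k\le\theta^{n-k}$ for $k\le n$. Hence, if $E$ is a floor of level $m$ and $S$ is a passage of level $k$ with $m<k\le n$, then
\begin{equation}\label{eq:passage}
D(S,E)\le C\theta^{n-m}\ell_m/\ell_n .
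\end{equation}
The same bound holds when $S$ is all or part of a passage of level $m\le n$, because then $D(S,E)\le C$.

\emph{Step 2. Choice of the towers.}
Fix $\varrho>1$ with $\varrho^2\theta<1$, and work in the natural extension of $\cR$. Since $\log|B|$ is integrable, there is $A$ such that the event ``$|B_{-k}|\le A\varrho^k$ for all $k\ge0$'' has probability at least $1/2$. This event depends only on the past. For $\vep>0$, consider also the event that $\lambda=B_*\lambda'$ with $\lambda'_1\ge(1-\vep)|\lambda'|$. It has positive probability, and by the last property in Section~\ref{se:rv} so does the intersection of the two events. By ergodicity, for almost every $T$ and every $\vep>0$, there are infinitely many $n$ such that
\[
|B_m|\le A\varrho^{n-m}\quad(1\le m\le n),\qquad \lambda^{(n)}=B_*\lambda',\quad\lambda'_1\ge(1-\vep)|\lambda'| .
\]
Take such $n$, with $\vep\to0$ and $n\to\infty$. Starting from level $n$, follow the path with matrix $B_*$. This gives $d$ towers with widths $\lambda'_a$ and heights at most $C/\ell_n$. Let $J$ be the interior of the base of the widest one, $w=\lambda_1'\asymp\ell_n$ its length, and $h$ its height.

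The other towers have total measure at most $C\vep$. Both $J$ and $T^hJ$ lie in an interval of length $|\lambda'|$. This gives (T1). Each floor of level $n$ consists of at most $|B_*|$ of the new floors, at least one of which lies over $J$. So on each side of each $\beta_i$ within $[0,1]$ there is such a floor at distance at most $C\vep w$. This gives (T2).

\emph{Step 3. Cancellations.}
Let $S$ be the orbit segment of length $j\le h$ starting at the midpoint $x$ of $J$. For $m\le n$, it splits into at most $|B_*|$ passages of level $n$, at most $|B_{k+1}|$ passages of level $k$ for each $m\le k<n$, and part of a passage of level $m$. There are at most $C\varrho^{n-m}$ pieces. By~\eqref{eq:passage}, $D(S,E)\le C(\varrho\theta)^{n-m}\ell_m/\ell_n$ for each floor $E$ of level $m$.

Let $\beta=\beta_i<1$. An interval $[\beta,\beta+u)\subset[0,1)$ splits into at most $C\varrho^{n-m}$ floors of each level $m\le n$ with $c\ell_m\le u$, and part of a floor of level $n$. The last piece has $D\le C$. Thus
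\[
D(S,[\beta,\beta+u))\le C+C\sum_{m\le n,\ c\ell_m\le u}(\varrho^2\theta)^{n-m}\frac{\ell_m}{\ell_n},
\]
and so
\[
\int_{w/2}^{1-\beta}D(S,[\beta,\beta+u))\,\frac{du}{u^2}\le\frac Cw+\frac C{\ell_n}\sum_{m\le n}(\varrho^2\theta)^{n-m}\le\frac Cw .
\]
All points of $S$ are at distance at least $w/2$ from $\beta$, and $j\le1/w$. Therefore
\[
\sum_{z\in S,\ z>\beta}\frac1{z-\beta}=\int_{w/2}^\infty\#\big(S\cap[\beta,\beta+u)\big)\,\frac{du}{u^2}=j\log\frac1w+O(1/w).
\]
The same holds on the left of each $\beta_i>0$. Since $\sum C_i^+=\sum C_i^-$, the main terms cancel in $(f_*')^{(j)}(x)$. So $w|(f_*')^{(j)}(x)|\le C$ for all $j\le h$, which gives (T3).
\end{proof}

\subsubsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem~\ref{tw:rot}]
Suppose first that $(a_n)$ is unbounded. Consider the infinitely many $n$ with $a_{n+1}>A_n$. Along them, \eqref{eq:shape} holds and $q_n\|q_n\alpha\|\to0$. Pass to a subsequence on which $f_0^{(q_n)}$ converges in law to some $P$. This measure has an exponential moment. It is non-lattice by Lemma~\ref{lm:cauchy}, and it is not Gaussian because its support is bounded below. Lemma~\ref{lm:cauchy} also shows that $f^{(q_n)}\circ T^{q_n}-f^{(q_n)}\to0$ in measure. Hence $f_0^{(mq_n)}$ converges in law to $P_m$ for every $m\ge1$. By Lemma~\ref{lm:weak}, $P_m\in\cL(\sigma)$. So $\sigma$ is continuous and Corollary~\ref{wn:resc} applies.

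Suppose now that $(a_n)$ is bounded. The sequences $(q_n)$ and $(q_n+q_{n+k})_n$ are rigidity sequences. By Lemmas~\ref{lm:weak} and~\ref{lm:cauchy}, the limit laws in Lemma~\ref{lm:tail} belong to $\cL(\sigma)$ and are non-lattice. So $\sigma$ is continuous, and Lemma~\ref{lm:dim} allows us to apply Proposition~\ref{pr:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:iet}]
Regular towers exist by Lemma~\ref{lm:iettowers} in case (a) and by Lemma~\ref{lm:rottowers} in case (b). Apply Proposition~\ref{pr:towers}.
\end{proof}

\end{document}
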